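\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}\newcommand{\LL}{\mathbb L}
\newcommand{\UU}{\mathbb U}\newcommand{\BB}{\mathbb B}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ee}{\mathbf e}
\newcommand{\mcD}{\mathcal D}\newcommand{\mcE}{\mathcal E}\newcommand{\mcF}{\mathcal F}
\newcommand{\mcG}{\mathcal G}\newcommand{\mcH}{\mathcal H}\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcK}{\mathcal K}\newcommand{\mcL}{\mathcal L}\newcommand{\mcM}{\mathcal M}
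\newcommand{\mcP}{\mathcal P}\newcommand{\mcU}{\mathcal U}\newcommand{\mcV}{\mathcal V}
\newcommand{\fF}{\mathfrak F}\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\MH}{MH}\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Coeff}{Coeff}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ori}{or}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator*{\colim}{colim}

\title[Stringy series of character stacks with arbitrary monodromy]{Stringy mixed Hodge series of type A character stacks with arbitrary monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a formula for the stringy mixed Hodge series of parabolic $\SL_n$-character stacks and their central quotients. There may be any number of punctures, and the monodromies need not be generic, regular or semisimple. The formula implies Betti topological mirror symmetry in each cohomological degree, in a form that exchanges the eigenvalues of the monodromies with a $B$-field. At the level of stringy $E$-polynomials it is explicit in terms of Schur functions. This extends a theorem of L. de Amorin and M. Mereb for one generic regular semisimple puncture. The proof compares flagged local systems on a surface and on an abelian cover as the eigenvalues vary.
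\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

T. Hausel and M. Thaddeus \cite{HT} predicted that the moduli spaces of $\SL_n$- and $\PGL_n$-Higgs bundles of degrees coprime to $n$ have the same stringy Hodge numbers. This is now a theorem of M. Groechenig, D. Wyss and P. Ziegler \cite{GWZ}, refined by D. Maulik and J. Shen \cite{MS}. Hausel stated the analogous conjecture for character varieties \cite[Conjecture 3.3]{Ha1}, and later asked which form mirror symmetry should take without coprimality \cite[Remark 3.30]{Ha2}.

Let $F_d\subset\SL_n$ be the central subgroup of order $d$. L. de Amorin and M. Mereb \cite[Theorem 1.1]{dAM} computed the stringy $E$-polynomials of $\SL_n/F_d$-character varieties with one generic regular semisimple monodromy, and deduced mirror symmetry for them. De Amorin \cite{dA} proved a motivic equality for all semisimple groups and generic tuples containing a regular class. For closed surfaces and coprime degree, an equality of mixed Hodge numbers follows from \cite{MS} and the $P=W$ theorem, which is now available for $\SL_n$ in every rank (\cite{OAI}, \cite{Su}). All these results assume genericity, which makes the moduli spaces orbifolds. Here we remove the assumptions on the monodromy from the theorem of \cite{dAM}, and we keep track of the cohomological degree.

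Let $\Sigma$ be a closed connected oriented surface of genus $g$, with a set $P$ of $k\geq1$ punctures. A \emph{dimension vector} of rank $n$ is a family $\alpha=(\alpha_{pj})_{p\in P,\,j\geq1}$ of non-negative integers with $\sum_j\alpha_{pj}=n$ for every $p$. Put
\[\delta(\alpha)=(2g-2+k)n^2-\sum\alpha_{pj}^2,\qquad \ee(x)=\exp(2\pi ix).\]
Let $a=(a_{pj})$ be complex numbers with $a\cdot\alpha\in\Z$. Let $X$ be the variety of solutions of
\[[A_1,B_1]\cdots[A_g,B_g]\prod_{p\in P}C_p=1,\qquad A_i,B_i\in\SL_n,\quad C_p\in\GL_n,\]
together with a $C_p$-invariant flag for each $p$, such that its $j$-th quotient has dimension $\alpha_{pj}$ and $C_p$ acts on it by the scalar $\ee(a_{pj})$. If these scalars are distinct, the flag is redundant and $C_p$ ranges over an arbitrary semisimple class. Otherwise one gets the usual resolutions of the closures of the remaining classes. The character stack is $\mcM^a=[X/\PGL_n]$. In general it is a singular Artin stack.

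The group $\Gamma=H^1(\Sigma,\frac1n\Z/\Z)\simeq F_n^{2g}$ acts on $\mcM^a$, and the cup product $\langle\ ,\ \rangle$ identifies $\Gamma$ with its character group. We write $\mcM^a(\SL_n/F_d)=[\mcM^a/F_d^{2g}]$. A \emph{discrete torsion} of a subgroup $\Lambda\subset\Gamma$ is an alternating bicharacter $\mcD$ of $\Lambda$. It determines a subgroup
\[\mathsf C(\Lambda,\mcD)=\{(\gamma,\kappa)\in\Lambda\times\Gamma:\langle\kappa,-\rangle|_\Lambda=\mcD(\gamma,-)\}.\]
A \emph{$B$-field} is a family $b=(b_{pj})$ of rational numbers with $b\cdot\alpha\in\Z$. In Section \ref{sec:def} we define the stringy mixed Hodge series $\MH_{st}^{\mcD,b}(\mcM^a/\Lambda)$ by integrating the cohomology of the twisted sectors over all semisimple automorphisms. It has Hodge variables $u,v$, and a variable $z$ for the cohomological degree. If $a$ is \emph{generic}, that is, $a\cdot\beta\notin\Z$ for all dimension vectors $0<\beta<\alpha$, it is the usual stringy mixed Hodge polynomial of an orbifold. Its value at $z=1$ is then the stringy $E$-polynomial. We write $q=uv$ and $\LL=qz^2$.

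For $\gamma,\kappa\in\Gamma$, let $K$ be the image of $(\gamma,\kappa):\pi_1(\Sigma)\to(\Q/\Z)^2$ and let $S\to\Sigma$ be the associated cover. Then $\ee(\gamma)$ and $\ee(\kappa)$ are characters of $K$. A dimension vector $\tilde\beta$ on a cover of $\Sigma$ gives a dimension vector $\beta$ on $\Sigma$ by summing over the fibers. Let $\fM^a_{\tilde\beta}(S)$ be the stack of $\GL$-local systems on the punctured cover with flags of type $\tilde\beta$ and eigenvalues $\ee(a_{pj})$. The series
\[\UU_K=\sum_{\tilde\beta}\big[H^*_c(\fM^0_{\tilde\beta}(S))\big]\,\LL^{-\delta(\tilde\beta)/2}x^\beta,\qquad \Log\UU_K=\sum_\beta\BB_{K,\beta}\,x^\beta\]
have coefficients in the representation ring of $K$. Here $[-]$ is the mixed Hodge series, $\delta(\tilde\beta)$ is computed on $S$, and $\Log$ is the inverse of the plethystic exponential $\Exp$. These series depend neither on $a$ nor on $b$.

\begin{thm}\label{main}
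For any $\alpha$, $a$, $b$, $\Lambda$ and $\mcD$ as above, $\MH_{st}^{\mcD,b}(\mcM^a/\Lambda)$ is the sum over $(\gamma,\kappa)\in\mathsf C(\Lambda,\mcD)$ of
\begin{equation}\label{eq:main}
Z_{\gamma,\kappa}=\frac{(\LL-1)\,\LL^{\delta(\alpha)/2}}{(q-1)(\LL-z)^{2g}}\Coeff_{x^\alpha}\Exp\Big((q-1)\sum_\beta\big(\BB_{K,\beta}\otimes\ee((a\cdot\beta)\kappa-(b\cdot\beta)\gamma)\big)^Kx^\beta\Big),
\end{equation}
where $\beta$ runs over the non-zero dimension vectors with $a\cdot\beta\in\Z$ and $b\cdot\beta\in\Z$. Moreover,
\begin{equation}\label{eq:explicit}
\Log\UU_K\big|_{z=1}=(q-1)\Log\Omega_K,
\end{equation}
where $\Omega_K$ is the function on $K$ whose value at an element of order $\ell$ is
\[\sum_\lambda\psi_\ell(\Omega_\lambda)^{|K|/\ell},\qquad \Omega_\lambda=s_\lambda(\mathbf q)^{2-2g-k}\prod_{p\in P}s_\lambda(\mathbf x_p\mathbf q).\]
\end{thm}

In the last formula, $\lambda$ runs over all partitions, $s_\lambda$ is a Schur function and $\psi_\ell$ is an Adams operation. The alphabet $\mathbf q$ is $(q^{-1/2},q^{-3/2},\dots)$, and $\mathbf x_p\mathbf q$ consists of the products of its letters with the $x_{pj}$. In the situation of \cite{dAM} only $\beta=\alpha$ contributes, and
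\[Z_{\gamma,\kappa}\big|_{z=1}=\frac{q^{\delta(\alpha)/2}}{|K|\,(q-1)^{2g-2}}\Coeff_{x_1\cdots x_n}\log\sum_\lambda\Omega_\lambda^{|K|}.\]

The formula has an evident symmetry. The action of $\SL_2(\Z)$ on $\Gamma^2$ permutes the subgroups $\mathsf C(\Lambda,\mcD)$, hence the pairs $(\Lambda,\mcD)$.

\begin{coro}\label{cor:mirror}
For all rational $a,b$ with $a\cdot\alpha,b\cdot\alpha\in\Z$ and every divisor $d$ of $n$,
\[\MH_{st}^{b}\big(\mcM^a(\SL_n/F_d)\big)=\MH_{st}^{a}\big(\mcM^b(\SL_n/F_{n/d})\big),\]
where the discrete torsions are trivial. More generally, $\MH_{st}^{\mcD,b}(\mcM^a/\Lambda)$ is invariant under the simultaneous action of $\SL_2(\Z)$ on $(\Lambda,\mcD)$ and on $(a,b)$.
\end{coro}

For one puncture with a trivial flag, $na$ is the degree and $nb$ is the power of the Hausel--Thaddeus gerbe. So the corollary contains the Betti form of their conjecture for all pairs of degrees, coprime to $n$ or not. If $b$ is generic, the right-hand side is a classical orbifold invariant, however singular $\mcM^a$ may be. When one monodromy is regular, no $B$-field is needed, and \cite[Corollary 1.2]{dAM} holds in each degree and without genericity.

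\begin{coro}\label{cor:regular}
Assume that the flag at some puncture is full, and let $a$ be arbitrary. Then $Z_{\gamma,\kappa}$ depends on $(\gamma,\kappa)$ only through $|K|$. If $\mcD$ is an $F_d$-discrete torsion of order $d/r$, that is, a power of that order of the cup product of $F_d^{2g}$, then $\MH_{st}^{\mcD,0}(\mcM^a(\SL_n/F_d))$ depends on $(d,\mcD)$ only through $\gcd(d,\frac nd,r)$.
\end{coro}

In the generic case the proof also controls the extension data. This gives a Betti analogue of the endoscopic decomposition of \cite{MS}, without using Higgs bundles.

\begin{coro}\label{cor:mhs}
Let $a$ be generic, $\kappa\in\Gamma$, and let $2F$ be the codimension of the fixed locus $(\mcM^a)^\kappa$. For every $i$ there is an isomorphism of mixed Hodge structures between $\kappa$-isotypic components
\[H^i_c(\mcM^a)_\kappa\simeq H^{i-2F}_c\big((\mcM^a)^\kappa\big)_\kappa(-F).\]
\end{coro}

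Our results are limited to type A. We do not evaluate $\UU_K$ for $z\neq1$, and the corollaries do not require it.

Let us indicate the origin of the ideas we use. The exchange of monodromy and $B$-field was predicted by S. Gukov and E. Witten \cite{GW}, and the action of $\SL_2(\Z)$ on discrete torsions is familiar in gauge theory \cite{AST}. Other formulations of mirror symmetry for singular moduli spaces use intersection cohomology \cite{Mau} or the BPS cohomology of loop stacks (\cite{BDIKP}, \cite{Kin}). Our definition is elementary and is close in spirit to the latter, but we prove no comparison with it. For $K$ trivial, \eqref{eq:explicit} is a formula of the kind found by T. Hausel, E. Letellier and F. Rodriguez-Villegas \cite{HLRV} for generic $\GL_n$-character varieties and by T. Scognamiglio \cite{Sco} for non-generic stacks.

Following A. Mellit \cite{Mel}, we add auxiliary punctures, let the eigenvalues vary and recover partial flags by Springer theory. Instead of his cells, we use relative positions of flags along the edges of a triangulation, as in \cite{FG}. A torus action kills the cohomology of most strata, as it does in the endoscopy of Hecke categories \cite{LY}. What remains fibers over the local systems on a cover. The delicate point is the equivariance of this reduction under deck transformations, which is what repeated eigenvalues require. We prove it by a localization argument resembling those for stable envelopes \cite{MO}. Non-generic eigenvalues are handled by a Harder--Narasimhan stratification, which splits by purity; compare \cite{Dav}.

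Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:flagged} we state a formula for the cohomology of flagged local systems and carry out the reduction to a cover. Its proof is completed in Section \ref{sec:nongeneric}. Section \ref{sec:stringy} proves Theorem \ref{main} and the corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mixed Hodge series}\label{sec:hodge}

Our stacks are quotients of complex varieties by linear algebraic groups. Sheaves have complex coefficients and functors are derived. As long as the local systems involved have finite monodromy, all constructions take place in mixed Hodge modules (\cite{Sai}, \cite{Tub}). Compactly supported direct images from stacks are bounded above and constructible in each degree.

For a graded mixed Hodge structure $H$, put
\[[H]=\sum_{i,j,j'}(-z)^iu^jv^{j'}\dim\gr_F^j\gr^W_{j+j'}H^i.\]
If a finite group acts, we replace dimensions by characters. We write $H\langle d\rangle=H[2d](d)$, so that $[H\langle d\rangle]=\LL^{-d}[H]$. The Adams operation $\psi_j$ raises $u,v,z,x_{pi}$ to the $j$-th power and sends a character $\chi$ to $h\mapsto\chi(h^j)$. With $\Exp=\exp\sum_j\psi_j/j$, we have $[\Sym H]=\Exp[H]$ for the graded symmetric algebra.

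We need two standard facts. First, $\Hom(\mathcal A,\mathcal B[1])=0$ if $\mathcal A$ and $\mathcal B$ are pure complexes of the same weight on a variety \cite[\S4.5]{Sai}. Second, consider an admissible variation of mixed Hodge structure on a torus, whose monodromy eigenvalues are roots of unity. Its generalized eigenspaces are subvariations, and if it is unipotent its weight graded pieces are constant. This follows from semisimplicity and the theorem of the fixed part \cite{SZ}.

A \emph{unipotent fibration} is a smooth morphism $\rho$, of relative dimension $d$, whose fibers are quotients of affine spaces by unipotent groups. The trace is then an isomorphism $\rho_!\C\simeq\C\langle-d\rangle$. If $\rho$ is representable, the restriction to a closed section is the trace followed by the Euler class of the normal bundle.

\subsection{Springer theory}\label{sec:springer}

A reference is \cite{BM}. Let $G$ be a product of general linear groups, $T$ its diagonal torus and $B\supset T$ a Borel subgroup. Quotients are taken for the conjugation action. The map $\rho:[B/B]\to[G/G]\times T$ is small and birational onto its image. So $\rho_!\C$ is a shift of the intersection complex of the image, and is canonically independent of $B$. We call these identifications the \emph{Springer isomorphisms}. Over regular eigenvalues they come from identifying an invariant flag with the decomposition into eigenlines.

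For a local system $\mcU$ on $T$, let $\Ind^G\mcU$ be the direct image on $[G/G]$ of its pullback to $[B/B]$. Up to shift, it is the intermediate extension of its restriction to any dense open substack.

Let $MU\supset T$ be a parabolic subgroup with Levi factor $M\supset T$, let $B_M$ be a Borel subgroup of $M$, and let $\xi\in T$ be central in $M$. The Weyl group of $M$ acts on the restriction of $\rho_!\C$ to $[G/G]\times\{\xi\}$. Its sign-isotypic part is canonically the direct image of $\C\langle-\dim M/B_M\rangle$ from $[\xi U/MU]$.

\subsection{Complexes on tori}

Let $I$ be a finite set and $s\in(\C^\times)^I$. The \emph{Kummer sheaf} $\mcK_s$ is the rank one local system on $\Gm^I$, trivialized at the identity, with monodromy $s_i$ in the $i$-th variable. Let $\mcU_{s,j}$ be the exterior product of the local systems on $\Gm$ whose monodromies are Jordan blocks of size $j$ with eigenvalues $s_i$. We call a complex $\mcG$ on $\Gm^I$ \emph{$s$-null} if $H_c^*(\mcG\otimes\mcK_s)=0$. An \emph{$s$-chain} is a zigzag of morphisms with $s$-null cones.

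\begin{lema}\label{mellin}
\begin{enumerate}
\item A complex is $s$-null if and only if all simple constituents of its perverse cohomology are. Hence an $s$-chain induces isomorphisms on perverse cohomology in the Serre quotient by the $s$-null perverse sheaves.
\item These isomorphisms are determined by the maps that the chain induces on $H_c^*(-\otimes\mcU_{s,j})$ for $j\geq1$.
\item If $\mcG$ is $s$-null for all $s$ outside a finite set, its cohomology sheaves are local systems, with constituents $\mcK_s^{-1}$ for $s$ in that set.
\end{enumerate}
\end{lema}
\begin{proof}
Let $R=\C[\Z^I]$ and let $\mathcal R$ be the tautological local system of $R$-modules. By a theorem of Gabber and Loeser, $\mathsf M(\mcG)=R\Gamma(\mathbb D\mcG\otimes\mathcal R)$ has finitely generated cohomology, and it is concentrated in degree zero if and only if $\mcG$ is perverse (\cite[\S3.4]{GL}; see \cite[Theorem 3.2]{LMW} for the complex topology). So $\mathsf M$ is exact on perverse sheaves and kills no non-zero one.

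By Verdier duality, the completion of $H^i\mathsf M(\mcG)$ at $s^{-1}$ is $\varprojlim_jH_c^{-i}(\mcG\otimes\mcU_{s,j})^*$. It vanishes for all $i$ exactly when $\mcG$ is $s$-null. Thus the completed functor is exact, and is faithful on the Serre quotient. This gives (1) and (2).

For (3), we may assume that $\mcG$ is a simple perverse sheaf. Then $\mathsf M(\mcG)$ is a non-zero module of finite length. Its $|I|$-th Tor with the residue field at some $s^{-1}$ is therefore non-zero. This group is $\Hom(\mcK_s[|I|],\mathbb D\mcG)$, so $\mcG\simeq\mcK_s^{-1}[|I|]$.
\end{proof}

\subsection{Stringy series}\label{sec:def}

Let $\mcH$ be a family of graded mixed Hodge structures on a variety $Y$. Assume that each $\mcH^i$ is an admissible variation on the strata $Y'$ of some stratification. We put
\[\int_Y\mcH=\sum_i(-z)^i\sum_{Y'}E(Y',\mcH^i;u,v),\]
where $E$ is the $E$-polynomial of compactly supported cohomology. By additivity, this does not depend on the stratifications.

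For $\gamma\in\Gamma$ and semisimple $w\in\PGL_n$, the \emph{twisted sector} is $[X^{w,\gamma}/Z(w)]$, where $X^{w,\gamma}$ is the fixed locus of $(w,\gamma)$ and $Z(w)$ is the centralizer. At a fixed point, $(w,\gamma)$ acts on the three-term tangent complex given by the group action and the defining equation. The \emph{Fermionic shift} $F$ is half the virtual rank of the moving part, that is, half the virtual codimension of the sector.

A lift of $w$ to $\GL_n$ has a determinant on each non-zero quotient of each flag. Pull back the Kummer sheaf with monodromies $\ee(b_{pj})$ along these determinants. As $b\cdot\alpha\in\Z$, the result descends to a local system $\mcL_b$ on the inertia stack. It is the transgression of the flat gerbe defined by the character $\ee(b)$ of $\pi_1\big((\prod\GL_{\alpha_{pj}})/\Gm\big)$.

\begin{Def}
Let $\mcH_{\gamma,\kappa}(w)$ be the $\kappa$-isotypic part of $\bigoplus_YH_c^*(Y,\mcL_b)\langle-F(Y)\rangle$, where $Y$ runs over the components of the twisted sector. These form a family over the variety $\mathfrak c$ of semisimple classes of $\PGL_n$. We set
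\[Z_{\gamma,\kappa}=\int_{\mathfrak c}\mcH_{\gamma,\kappa},\qquad\MH_{st}^{\mcD,b}(\mcM^a/\Lambda)=\sum_{(\gamma,\kappa)\in\mathsf C(\Lambda,\mcD)}Z_{\gamma,\kappa}.\]
\end{Def}

The sum over $\kappa$ selects the $\mcD(\gamma,-)$-isotypic part under $\Lambda$, as usual for discrete torsion. If $a$ is generic, $\PGL_n$ acts freely on $X$. Then only finitely many classes $[w]$ occur, and their sectors form the fixed locus $(\mcM^a)^\gamma$. So we recover the orbifold definition, and at $z=1$, $b=0$ the one in \cite{dAM}.

The isomorphisms of $\Gamma$ with $F_n^{2g}$ and with its character group each involve a sign convention. We fix the two signs in Section \ref{sec:contributions}.

\section{A formula for flagged local systems}\label{sec:flagged}

\subsection{The formula}

Fix $\gamma,\kappa\in\Gamma$, with the associated $K$ and $S$. Fix also a subgroup $K_0\subset K$ on which $\kappa$ is injective, and put $m=|K_0|$ and $\Sigma'=S/K_0$. We will use $K_0=\ker\gamma$ and $K_0=1$.

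Since $H_1(\Sigma,\Z)$ is free, $\kappa$ is induced by a map from $\Sigma$ to the circle $(\R/\Z)/\kappa(K)$. So there is a continuous function
\[f:S\to\R/\Z,\qquad f(h\sigma)=f(\sigma)+\kappa(h)\quad\text{for }h\in K.\]
Choose a simplicial triangulation of $\Sigma$, with the punctures among its vertices, so fine that $f$ varies by less than $\frac1{2n}$ on each triangle of $S$. Perturb $f$ so that its values at vertices are rational, and so that vertices with equal values lie over the same vertex of $\Sigma$. Adding a puncture with a trivial flag and $a_{p1}=b_{p1}=0$ changes nothing in our statements. Hence we assume that $P$ is the set of all vertices; in particular $k\geq3$. Let $P'$ be its preimage in $\Sigma'$ and $\chi'=-\chi(\Sigma'\setminus P')$. There are $2\chi'$ triangles in $\Sigma'$.

The increments $\int_edf$ along edges form a rational cocycle on $\Sigma$. The dual cycle lies in $\Sigma\setminus P$. So it defines a Kummer sheaf of finite order on the torus of rank one local systems on $\Sigma\setminus P$. On any stack of local systems on a finite cover of $\Sigma\setminus P$, we write $\mcL$ for the pullback of this sheaf under the determinant of the direct image. It is equivariant under deck transformations and multiplicative under direct sums.

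An \emph{index set} on $\Sigma'$ is a finite set $I$ over $P'$ whose fibers $I_p$ all have the same size $\rk I$. An \emph{order} on $I$ is a total order on each $I_p$. Given an order, let $\fF_I$ be the stack of local systems on $\Sigma'\setminus P'$ with an invariant full flag near each $p$, whose steps are indexed by $I_p$. The eigenvalues define $t:\fF_I\to\Gm^I$, with image in the subtorus $T_I=\{\prod t_i=1\}$. Put
\[\mcF_I=t_!\mcL\langle\delta(I)/2\rangle\otimes\ori(I),\qquad\delta(I)=\chi'(\rk I)^2-|I|,\qquad\ori(I)=\bigotimes_{p\in P'}\det\C^{I_p}.\]
The lines $\det\C^{I_p}$ sit in degree zero, and an order trivializes them. By the Springer isomorphisms, $\mcF_I$ does not depend on the order. It is therefore functorial for \emph{symmetries}, by which we mean pairs $(h,\varphi)$ of an element $h\in K$ and a bijection of index sets covering $h$.

A \emph{lift} of $I$ is a map $\pi$ over $P'$ from $I$ to the vertices of $S$ whose fibers all have the same size. It makes $I$ an index set $(I,\pi)$ on $S$. Put $s(\pi)_i=\ee(f(\pi(i)))$.

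\begin{thm}\label{formula}
For each non-empty index set $I$ there is a graded admissible variation of mixed Hodge structure $\mcV_I$ on $T_I$ which agrees with $\mcH^*\mcF_I$ on a dense open subset. Its constituents are of the form $\mcK_{s(\pi)}^{-1}$, for lifts $\pi$. The following isomorphisms hold, compatibly with symmetries and with the mixed Hodge structures of the stalks.
\begin{enumerate}
\item $\mcV_I\simeq\big(\bigoplus_\pi\mcV_{I,\pi}\big)^{K_0}$, where $\pi$ runs over the lifts of $I$ and $\mcV_{I,\pi}$ is the corresponding variation for $S$.
\item For a canonical finite filtration, $\gr\mcH^*\mcF_I\simeq\bigoplus_{\mcJ}\boxtimes_{J\in\mcJ}\mcV_J$, where $\mcJ$ runs over the partitions of $I$ into non-empty index sets.
\end{enumerate}
\end{thm}

The next two subsections contain the geometry behind (1). The theorem is proved in Section \ref{sec:nongeneric}.

\subsection{Reduction to a cover}

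A point of $\fF_I$ consists of a vector space with three full flags for each triangle, and a gluing for each edge that matches the flags at its two ends. For an edge $e$ from $p$ to $p'$, the relative position of these two flags is a bijection $w_e:I_p\to I_{p'}$. The families $(w_e)$ index a stratification of $\fF_I$.

On a stratum, the gluings along $e$ form a torsor under the connected solvable group that preserves both flags. Scale the gluing by $\lambda$ on the $i$-th graded line at $p$. This multiplies $t_i$ by $\lambda$ and $t_{w_e(i)}$ by $\lambda^{-1}$, and scales the gluing of the determinant by $\lambda$. So, with the dual cycle suitably oriented, the monodromy of $\mcL\otimes t^*\mcK_s$ in $\lambda$ is
\begin{equation}\label{eq:monodromy}
s_i\,\ee\Big(\int_edf\Big)\,s_{w_e(i)}^{-1}.
\end{equation}

\begin{lema}\label{vanishing}
If \eqref{eq:monodromy} differs from $1$ for some $e$ and $i$, the compactly supported cohomology of the stratum with coefficients in $\mcL\otimes t^*\mcK_s$ vanishes.
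\end{lema}
\begin{proof}
Forget the gluing along $e$. Each fiber of this map is the product of a torus and an affine space, and our rank one local system is non-trivial on it.
\end{proof}

Let $S'\to\Sigma'$ be either $S\to\Sigma'$ or the trivial double cover. Let $\pi$ be a map over $P'$ from $I$ to the vertices of $S'$, whose fibers have constant size on each component. Define $\fF_{I,\pi}$ and $\mcF_{I,\pi}$ by taking products over the components. An order on $I$ is \emph{adapted} if the fibers of $\pi$ are intervals and, on each triangle, the three vertices induce at most two different orders on the sheets of $S'$. A bijection $w_e$ is \emph{good} if $\pi(i)$ and $\pi(w_e(i))$ are the ends of a lift of $e$ for every $i$.

\begin{prop}\label{reduction}
Assume that \eqref{eq:monodromy} equals $1$ for all $i$ only when $w_e$ is good. Then each adapted order determines an $s$-chain of complexes of mixed Hodge modules
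\[\mcF_I\longrightarrow\mcF'\longleftarrow\mcF_{I,\pi}.\]
\end{prop}
\begin{proof}
Let $Z\subset\fF_I$ be the locus where all $w_e$ are good. Coarsen each full flag to a filtration indexed by the sheets. Then $w_e$ is good exactly when the two filtrations along $e$ have a common splitting, that is, a grading by sheets that induces both. So $Z$ is locally closed, and it is open in a closed union of strata $\overline Z$. By Lemma \ref{vanishing}, the maps
\[t_!\mcL\longrightarrow t_!(\mcL|_{\overline Z})\longleftarrow t_!(\mcL|_Z)\]
have $s$-null cones.

Two filtrations with the same order and a common splitting coincide. As the order is adapted, the three filtrations on a triangle therefore have a common splitting at each point of $Z$. Passing to graded spaces $\bigoplus_\sigma E_\sigma$ gives a morphism $Z\to\fF_{I,\pi}$, which is compatible with $t$ and with $\mcL$.

For an edge or a triangle $c$, let $U_c$ be the unipotent group with Lie algebra $\bigoplus\Hom(E_{\sigma'},E_\sigma)$, summed over the pairs of sheets with $\sigma<\sigma'$ at all vertices of $c$. It is the group of filtered automorphisms that act trivially on the graded space. The full flags are determined by their images in the graded spaces. Hence $Z\to\fF_{I,\pi}$ is a unipotent fibration with fibers
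\[\Big[\prod_eU_e\Big/\prod_\Delta U_\Delta\Big],\]
where $\Delta$ runs over the triangles.

To find its dimension, assign half of each edge to each adjacent triangle, and fix a triangle and a pair of sheets. If the three vertices order the pair in the same way, it is counted $\frac32-1$ times. Otherwise exactly one edge counts it, with weight $\frac12$. So the relative dimension is $\chi'\sum_{\{\sigma,\sigma'\}}\dim E_\sigma\dim E_{\sigma'}$, which equals $\frac12(\delta(I)-\delta(I,\pi))$. The trace, together with the trivializations of $\ori(I)$ and $\ori(I,\pi)$ given by the order, completes the chain.
\end{proof}

Since $\kappa$ is injective on $K_0$, the function $f$ separates the sheets of $S\to\Sigma'$. So the hypothesis holds when $\pi$ is a lift and $s=s(\pi)$.

\subsection{Dependence on the order}

\begin{lema}\label{vertex}
Let $\pi$ be a lift with fibers of size $r$, and let $\mcU=\mcU_{s(\pi),j}$. Take two adapted orders that differ only at a vertex $p$. For sheets $\sigma\neq\sigma'$ near $p$, let $2\iota(\sigma,\sigma')$ be the number of times their relative order changes along the link of $p$. Then the two isomorphisms $H_c^*(\mcF_I\otimes\mcU)\simeq H_c^*(\mcF_{I,\pi}\otimes\mcU)$ given by Proposition \ref{reduction} differ by the sign
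\[\prod(-1)^{r^2(1+\iota(\sigma,\sigma'))}.\]
The product runs over the unordered pairs of sheets on which the two orders disagree at $p$.
\end{lema}
\begin{proof}
The factors $(-1)^{r^2}$ come from the trivializations of $\ori(I)$ and $\ori(I,\pi)$. We disregard these lines from now on, and write $s=s(\pi)$.

\emph{Step 1: a local model.} Let $G=\GL(\C^{I_p})$, let $T$ be its diagonal torus, and let $M$ be the Levi subgroup defined by $\pi$. Let $D$ be the closed star of $p$, with boundary vertices $p_1,\dots,p_l$ in cyclic order. The order of the sheets at $p_i$ defines a parabolic subgroup $MU_i$. The stack
\[Q=[(U_1\times\dots\times U_l\times M)/M]\]
classifies local systems on the punctured disc $D$ with a filtration by sheets at each $p_i$ and a chosen common splitting along each boundary edge. The monodromy around $p$ is the product map $\mu_G:Q\to[G/G]$. The monodromy of the graded local system on the boundary is the projection $\mu_M:Q\to[M/M]$. Write $\mcU=\mcU_p\boxtimes\mcU'$, with $\mcU_p$ on $T$, and put
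\[\mcG=\mu_{M!}\mu_G^*\Ind^G\mcU_p,\qquad\mcE=\Ind^M\mcU_p.\]
Neither depends on the order at $p$.

Given that order, $\mcG$ is the direct image of $\mcU_p$ from the stack $\tilde Q$ obtained by adding an invariant full flag at $p$. Stratify $\tilde Q$ by the positions of this flag relative to the filtrations at the $p_i$. Let $Z_D$ be the stratum where all edges $pp_i$ are good. As before, $Z_D\to[B_M/B_M]$ is a unipotent fibration, with fibers $[\prod_{e\subset D}U_e/\prod_{\Delta\subset D}U_\Delta]$. It is representable, because each $U_\Delta$ acts freely on the factor of its boundary edge. The graded local systems form a section, which is closed in $\tilde Q$.

Let $\epsilon_i$ be $1$ if $\sigma<\sigma'$ at $p_i$ and $0$ otherwise, and define $\epsilon$ similarly at $p$. The multiplicity of $\Hom(E_{\sigma'},E_\sigma)$ in the normal bundle of the section is
\[\sum_i\epsilon_i\epsilon_{i+1}+\epsilon\sum_i(\epsilon_i-\epsilon_i\epsilon_{i+1})=\sum_i\epsilon_i\epsilon_{i+1}+\epsilon\,\iota(\sigma,\sigma').\]
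So reversing $\sigma,\sigma'$ at $p$ replaces $\iota(\sigma,\sigma')$ copies of this bundle by their duals, or conversely. Hence both orders give the same relative dimension $d$, and their Euler classes in $H^{2d}(BM)$ satisfy
\[\eu'=\varepsilon\eu,\qquad\varepsilon=\prod(-1)^{r^2\iota(\sigma,\sigma')}.\]

\emph{Step 2: the other strata.} Let $\mathcal N$ be the direct image on $[M/M]$ of $\mcU_p$ from a stratum $Y\neq Z_D$. We claim that $\Hom(\mathcal N,\mcE[i])=0$ for all $i$. By Verdier duality, these groups are dual to the compactly supported cohomology of $Y\times_{[M/M]}[B_M/B_M]$. The coefficients are $\mcU_p$ on the first factor and $\mcU_p^\vee$ on the second.

The second factor refines the filtrations at the $p_i$ to full flags. Pick an edge $pp_i$ that is not good, and stratify by the relative position $w$ of the two full flags along it. Scaling the gluing on the line indexed by $c\in I_p$ produces a monodromy with eigenvalue $s_c/s_{w(c)}$. For some $c$ this is not $1$, since $w$ does not preserve the sheets. The claim follows as in Lemma \ref{vanishing}.

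Restriction to $Z_D$ and the trace now give bijections
\[\Hom(\mcG,\mcE[i])\simeq\Hom(\mcE\langle-d\rangle,\mcE[i]).\]
Let $\phi:\mcG\to\mcE\langle-d\rangle$ correspond to the identity. Restriction to the section is then the morphism $\res=\eu\cdot\phi:\mcG\to\mcE$. The second order gives $\phi'$ and $\res'=\eu'\cdot\phi'$. By the bijection above, $\phi'=\nu\phi$ for some endomorphism $\nu$ of $\mcE$.

\emph{Step 3: $\nu=\varepsilon$.} As $\mcE$ is an intermediate extension, it suffices to check this on the stalks at elements $y\in T$ that are regular in $G$. We work in the $T$-equivariant cohomology of these stalks. There $\res$ is the restriction $\mcG_y\to(\Ind^G\mcU_p)_y$ to the identity of $\prod U_i$, followed by the projection onto the summand $\mcE_y$. This description does not involve the order, so $\res=\res'$ on the stalk.

The identity is the only $T$-fixed point of $\prod U_i$. By the localization theorem, $\res$ becomes surjective over the fraction field of $H^*(BT)$, and so does $\phi$. Since $\eu$ is a product of roots, the equality $\eu\cdot\phi=\eu'\cdot\nu\phi$ gives $\nu=\varepsilon$.

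\emph{Step 4: globalization.} Let $Y_0\subset\fF_I$ be the locus where all edges not containing $p$ are good. By Lemma \ref{vanishing}, it has the same cohomology as $\fF_I$ with coefficients in $\mcL\otimes t^*\mcU$. Let $\mathfrak Y$ be defined like $\fF_{I,\pi}$, but without flags over $p$. Add to $Y_0$ the choice of common splittings along the boundary edges of $D$. The resulting stack is a unipotent fibration over $Y_0$, and also over $\mathfrak Y\times_{[M/M]}\tilde Q$.

The sheaf $\mcL\otimes\mcU'$ is pulled back from $\mathfrak Y$. So, up to shift,
\[H_c^*(\mcF_I\otimes\mcU)\simeq H_c^*(\mathfrak Y,\mcG\otimes\mcL\otimes\mcU'),\qquad H_c^*(\mcF_{I,\pi}\otimes\mcU)\simeq H_c^*(\mathfrak Y,\mcE\otimes\mcL\otimes\mcU').\]
These identifications do not refer to the flag at $p$, so they commute with the Springer isomorphisms. By transitivity of restrictions and of traces, they turn the two isomorphisms of the statement into the maps induced by $\phi$ and $\phi'=\varepsilon\phi$.
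\end{proof}

\section{The case of non-generic eigenvalues}\label{sec:nongeneric}

\subsection{Harder--Narasimhan strata}

Fix an order on $I$ and rational weights $\theta_i$ that decrease strictly along each $I_p$. The slope of a non-empty index subset $J$ is $\sum_{i\in J}\theta_i/\rk J$. We choose the weights so that distinct subsets have distinct slopes. They turn the points of $\fF_I$ into filtered local systems. A local subsystem inherits flags, whose jumps form an index subset, and this gives its slope.

By our choice, semistable objects are stable, and Harder--Narasimhan types are the partitions $\mcJ$ of $I$ into index sets, listed by decreasing slope. Let $\fF_I^{st}\subset\fF_I$ be the stable locus, and define $\mcF_I^{st}$ from it in the same way as $\mcF_I$.

\begin{lema}\label{HN}
The filtration of $\mcF_I$ by Harder--Narasimhan strata splits, and gives
\begin{equation}\label{eq:HN}
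\mcF_I\simeq\bigoplus_\mcJ\boxtimes_{J\in\mcJ}\mcF_J^{st}.
\end{equation}
Here $\bigotimes_J\ori(J)$ is identified with $\ori(I)$ by concatenation in order of decreasing slope.
\end{lema}
\begin{proof}
Replace the punctures by boundary circles. For filtered local systems $E'$ and $E''$, consider the sheaf equal to $\Hom(E'',E')$ in the interior and to the filtered homomorphisms on the boundary. Its cohomology governs filtered extensions of $E''$ by $E'$, and its Euler characteristic is $-\chi'\rk E'\rk E''$. By Poincar\'e duality, its $H^2$ is dual to the space of morphisms $E'\to E''$ that strictly raise the weights.

This space vanishes if $E'=E''$ is stable. So $\fF_J^{st}$ is smooth. It also vanishes if all slopes of $E'$ exceed those of $E''$. So the stratum of type $\mcJ$ is a unipotent fibration over $\prod_J\fF_J^{st}$, of relative dimension
\[\chi'\sum_{\{J,J'\}}\rk J\rk J'=\tfrac12\Big(\delta(I)-\sum_J\delta(J)\Big).\]
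This identifies the graded pieces of the filtration.

Let $N_I$ be the product of $\Gm^I$ and the affine character variety of $\Sigma'\setminus P'$ in rank $\rk I$. Both $t$ and $\mcL$ come from $N_I$. The graded lines of the flags have weight one for the scalars, so $\fF_J^{st}$ is the product of $B\Gm$ and a smooth variety. That variety is projective over $N_J$. Indeed, the weights define an ample line bundle on the product of the flag varieties, and the Hilbert--Mumford criterion identifies stability for it with slope stability, as in \cite{King}. Finally, the direct sum map $\prod_JN_J\to N_I$ is finite \cite{Vin}.

Therefore the direct image of $\mcL$ from each stratum to $N_I$ is pure of weight zero. By Section \ref{sec:hodge}, all connecting morphisms vanish on $N_I$. We conclude by pushing forward to $\Gm^I$.
\end{proof}

\begin{lema}\label{constant}
The cohomology sheaves of $\mcF_I^{st}$ are local systems on $T_I$, with constituents $\mcK_{s(\pi)}^{-1}$ for lifts $\pi$.
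\end{lema}
\begin{proof}
Multiplying $s$ by a constant does not change $\mcK_s|_{T_I}$. By Lemma \ref{mellin}(3) for the torus $T_I$, it suffices to show that $\mcF_I^{st}$ is $s$-null when $s$ is not a constant multiple of any $s(\pi)$. If Lemma \ref{vanishing} applies to every stratum, then $\mcF_I$ is $s$-null, and so is its summand $\mcF_I^{st}$.

Otherwise there are bijections $w_e$ for which \eqref{eq:monodromy} always equals $1$. Let $I'$ be the set of those $i\in I$ such that $s_i=\ee(f(\sigma))$ for a vertex $\sigma$ of $S$ over the same puncture as $i$. After rescaling $s$, it is non-empty. The $w_e$ preserve $I'$ and are compatible with $i\mapsto\sigma$. As $S$ is connected, $I'$ is an index set and $i\mapsto\sigma$ is a lift of it. By the assumption on $s$, the complement $I''$ is non-empty too.

Proposition \ref{reduction} applies to the trivial double cover, with $I'$ on the first sheet and $I''$ on the second. It gives
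\[H_c^*(\mcF_I\otimes\mcK_s)\simeq H_c^*\big((\mcF_{I'}\boxtimes\mcF_{I''})\otimes\mcK_s\big).\]
Expand both sides by \eqref{eq:HN}, using the restrictions of the weights $\theta$ on the right. The right-hand side consists of those terms of the left-hand side for which $\mcJ$ refines $\{I',I''\}$. Dimensions are finite in each degree, so all the other terms vanish. One of them is the term $\mcJ=\{I\}$.
\end{proof}

\subsection{Proof of Theorem \ref{formula}}

Put $\mcV_I=\mcH^*\mcF_I^{st}$. By Lemma \ref{constant}, it is an admissible variation with the stated constituents. The term $\mcJ$ of \eqref{eq:HN} is supported on the subtorus $T_\mcJ=\prod_JT_J$. So $\mcV_I$ agrees with $\mcH^*\mcF_I$ outside the $T_\mcJ$ with $\mcJ\neq\{I\}$. A local system on $T_I$ is determined by its restriction to a dense open subset. Hence $\mcV_I$ is independent of the choices and functorial for symmetries.

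\begin{proof}[Proof of (1)]
For a lift $\pi$, put $s=s(\pi)$, and let $\mcV_I^\pi\subset\mcV_I$ be the generalized eigenspace with constituent $\mcK_s^{-1}|_{T_I}$. Two lifts give the same constituent exactly when they differ by an element of $K_0$, which acts freely on lifts. So $\mcV_I$ is the direct sum of the $\mcV_I^\pi$ over the $K_0$-orbits.

Choose an adapted order. After a shift, $\mcV_I^\pi$ and $\mcV_{I,\pi}$ are summands of the perverse cohomology of $\mcF_I$ and $\mcF_{I,\pi}$. They contain all the constituents isomorphic to $\mcK_s^{-1}|_{T_I}$, and this sheaf is not $s$-null. By Proposition \ref{reduction} and Lemma \ref{mellin}(1), both map isomorphically onto the largest subobject of the perverse cohomology of $\mcF'$ that has only this constituent. We obtain an isomorphism of variations $\mcV_I^\pi\simeq\mcV_{I,\pi}$. By Lemma \ref{mellin}(2), a change of order at one vertex multiplies it by the sign of Lemma \ref{vertex}. In particular, it only depends on the orders of the sheets.

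Let $\vartheta\in\R/\Z$ be different from the values of $f$ at the vertices. Order the sheets over each vertex by the representatives of $f-\vartheta$ in $(0,1)$. This is adapted, because $f$ varies by less than $1/m$ on each triangle. Call the resulting isomorphism $\Phi_{\pi,\vartheta}$. By transport of structure, a symmetry $(h,\varphi)$ carries it to $\Phi_{h\pi\varphi^{-1},\vartheta+\kappa(h)}$. We claim that
\begin{equation}\label{eq:sweep}
\Phi_{\pi,\vartheta+\kappa(h)}=\Phi_{\pi,\vartheta}\qquad\text{for all }h\in K.
\end{equation}
Granting this, for fixed $\vartheta$ the maps $\Phi_{\pi,\vartheta}$ define a morphism $\mcV_I\to\bigoplus_\pi\mcV_{I,\pi}$ that commutes with symmetries. The symmetries $(h,\mathrm{id})$ with $h\in K_0$ act trivially on $\mcV_I$. So the morphism is an isomorphism onto the $K_0$-invariants.

To prove \eqref{eq:sweep}, let $\vartheta$ increase. When it passes $f(\sigma)$ for a vertex $\sigma$ of $S$, the sheet $\sigma$ moves from the first place to the last. Vertices with the same value lie over distinct, non-adjacent vertices of $\Sigma'$. So they can be moved one at a time, through adapted orders.

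At a neighbor of $\sigma$, the sheet of $\sigma$ is first or last according to whether $f$ is larger or smaller there. Hence $2\iota(\sigma,\sigma')$ is the number of triangles in which $\sigma$ has the middle value of $f$. This number depends only on the image $p\in P$ of $\sigma$; call it $2\iota_p$. The move thus contributes the sign $(-1)^{r^2(m-1)(1+\iota_p)}$.

While $\vartheta$ increases by $\kappa(h)$, it passes the same number of vertices over each $p\in P$. Each of the $2(2g-2+k)$ triangles of $\Sigma$ has one middle vertex, so
\[\sum_{p\in P}(1+\iota_p)=k+(2g-2+k).\]
This is even, and the total sign is $1$.
\end{proof}

\begin{proof}[Proof of (2)]
By Lemmas \ref{HN} and \ref{constant}, $\mcH^*\mcF_I$ is a direct sum of local systems on the distinct closed subtori $T_\mcJ$. Filter it by the dimension of the support of its sections. The graded sheaf splits canonically into pieces indexed by $\mcJ$. By \eqref{eq:HN}, the piece $\mcJ$ is identified with $\boxtimes_J\mcV_J$, compatibly with the mixed Hodge structures of the stalks. We show that this identification is independent of the order and the weights. Compatibility with symmetries then follows by transport of structure.

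It suffices to work near a general point of $T_\mcJ$. There the eigenvalues at each puncture are distinct, because there are at least two punctures. The only strata that occur are indexed by partitions coarser than $\mcJ$. Among them, $\mcJ$ has the highest polygon, so its stratum is closed. The piece in question is the subsheaf $\mcH_\mcJ$ of sections supported on $T_\mcJ$. Disregarding the lines $\ori$, the identification $\phi:\mcH_\mcJ\to\boxtimes_J\mcV_J$ is the restriction to the closed stratum followed by the trace.

The factors $E_J$ have disjoint eigenvalues, so there are no morphisms between them. Hence the closed stratum is representable over $\prod_J\fF_J$, and the direct sums form a closed section. Restriction to this section is a map $\res$ that does not depend on the choices, and $\res=\eu\cdot\phi$. Fix a puncture $p$, and let $c_i$ be the Chern classes of the eigenlines at $p$. The cellular cochain complex of the sheaf in the proof of Lemma \ref{HN} shows that
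\[\eu=\prod_{J\text{ before }J'}\ \prod_{i\in J_p,\ i'\in J'_p}(c_i-c_{i'})^{\chi'}.\]

The $c_i$ preserve $\mcH_\mcJ$ and commute with $\phi$. The dual of a stalk of $\boxtimes_J\mcV_J$ is a finite free module over $H^*(B\Gm^\mcJ)$. On it, $\eu$ acts as a non-zero polynomial plus a nilpotent operator, hence injectively. So $\eu$ acts surjectively on $\boxtimes_J\mcV_J$ and on $\mcH_\mcJ$.

A second choice gives $\phi'$ and $\eu'=\varepsilon\eu$. Here $\varepsilon$ is the product of $(-1)^{\chi'\rk J\rk J'}$ over the pairs whose order is reversed. Then $(\phi-\varepsilon\phi')\circ\eu=0$, so $\phi'=\varepsilon\phi$. Since $\chi'\equiv|P'|\pmod 2$, the concatenation isomorphism $\bigotimes_J\ori(J)\simeq\ori(I)$ changes by the same sign $\varepsilon$. The two signs cancel.
\end{proof}

\section{Stringy series of type A parabolic character stacks}\label{sec:stringy}

\subsection{Preparations}

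From now on $K_0=\ker\gamma$, so that $\Sigma'$ is the cyclic cover defined by $\gamma$. The group $K/K_0$ acts on
\[\mathcal A=\bigoplus_{\tilde\beta}H_c^*\big(\fM^a_{\tilde\beta}(\Sigma'),\mcL\big)\langle\delta(\tilde\beta)/2\rangle\,x^\beta.\]

\begin{prop}\label{log}
With coefficients in the representation ring of $K/K_0$,
\[\Log[\mathcal A]=\sum_{a\cdot\beta\in\Z}\big(\BB_{K,\beta}\otimes\ee((a\cdot\beta)\kappa)\big)^{K_0}x^\beta.\]
\end{prop}
\begin{proof}
A \emph{colored} index set is an index set with a map to the positive integers. Its isomorphism class is a dimension vector $\tilde\beta$, and its automorphism group is the product of the symmetric groups $S_{\tilde\beta_{pj}}$. If $i$ has color $j$ and lies over $p\in P$, put $a_i=a_{pj}$ and $\xi_i=\ee(a_i)$. Then $\xi\in T_I$ if and only if $a\cdot\beta\in\Z$.

A colimit over the groupoid of colored index sets is the direct sum, over $\tilde\beta$, of the invariants under automorphisms. The line $\ori(I)$ turns invariants into sign-isotypic parts. Moreover, $\delta(I)-\delta(\tilde\beta)=\sum(\tilde\beta_{pj}^2-\tilde\beta_{pj})$ accounts for the shift in Section \ref{sec:springer}. Hence
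\begin{equation}\label{eq:colim}
\mathcal A\simeq\colim_I(\mcH^*\mcF_I)_\xi.
\end{equation}
Colored index sets with a partition form the free symmetric monoidal groupoid on the non-empty colored index sets. So the two parts of Theorem \ref{formula} give
\begin{equation}\label{eq:logA}
\Log[\mathcal A]=\Big[\colim_{I\neq\emptyset}(\mcV_I)_\xi\Big]=\Big[\colim_{(I,\pi)}(\mcV_{I,\pi})_\xi\Big]^{K_0}.
\end{equation}
The last colimit is over the non-empty colored index sets on $S$.

The torus of rank one local systems on the punctured surface $S$ is generated by scalings of gluings, and so is its fundamental group. For $s=s(\pi)$, the monodromies \eqref{eq:monodromy} on $S$ are all $1$. Thus $\mcL\simeq t^*\mcK_{s(\pi)}^{-1}$ on $\fF_{I,\pi}$, up to a constant line on which symmetries act trivially. This isomorphism is equivariant, because both sides come from Kummer sheaves on that torus, on which $K$ acts by group automorphisms.

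It follows that $\mcV_{I,\pi}=\mcV^0_{I,\pi}\otimes\mcK_{s(\pi)}^{-1}$, where $\mcV^0_{I,\pi}$ is unipotent and is defined with constant coefficients. Theorem \ref{formula}(2) for $K_0=1$ holds for $\mcV^0$ as well. The first equality of \eqref{eq:logA}, for $S$ and $a=0$, therefore reads
\[\Log\UU_K=\Big[\colim_{(I,\pi)}(\mcV^0_{I,\pi})_1\Big].\]
The weight graded pieces of $\mcV^0_{I,\pi}$ are constant on $T_I$. So their stalks at $1$ and at $\xi$ are canonically isomorphic when $a\cdot\beta\in\Z$.

It remains to find the action of symmetries on the lines $(\mcK_{s(\pi)})_\xi$. Choose integers $n_i$ with $\sum n_i=-a\cdot\beta$. The path $\tau\mapsto(\ee(\tau(a_i+n_i)))_i$ joins $1$ to $\xi$ inside $T_I$. Transport the unit vector along it and multiply by $\ee(-\sum_in_if(\pi(i)))$. The resulting vector does not depend on the $n_i$. A symmetry $(h,\varphi)$ commutes with the transport and adds $\kappa(h)$ to each $f(\pi(i))$. In terms of these vectors, it acts by $\ee(-(a\cdot\beta)\kappa(h))$. On the dual lines it acts by the inverse, and the proposition follows.
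\end{proof}

\subsection{Stringy contributions}\label{sec:contributions}

We now prove \eqref{eq:main}. Let $\hat X$ be defined like $X$, but with $A_i,B_i\in\GL_n$. Let $\hat Z$ be the integral, over the semisimple classes of $w\in\GL_n$, of the cohomology of $[\hat X^{w,\gamma}/Z_{\GL_n}(w)]$ with coefficients in $\mcL\otimes\mcL_b$ and with the Fermionic shifts.

We first compute $\hat Z$. Let $A$ be the order of $\gamma$. As in \cite[Section 5.1]{dAM}, the monodromy of a fixed point permutes the eigenspaces of $w$, multiplying the eigenvalues by the $A$-th roots of unity prescribed by $\gamma$. So the spectrum of $w$ is the preimage of an effective divisor $\sum r_y[y]$ on $\Gm$ under the $A$-th power map. The eigenspaces for the $A$-th roots of $y$ form a flagged local system of rank $r_y$ on a cover of $\Sigma$. The choice of a root identifies this cover with $\Sigma'$. Hence the sector is
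\[\bigsqcup\ \prod_y\fM^a_{\tilde\beta_y}(\Sigma'),\]
where $\tilde\beta_y$ has rank $r_y$ and $\sum_y\beta_y=\alpha$. Its Fermionic shift is $\frac12\big(\delta(\alpha)-\sum_y\delta(\tilde\beta_y)\big)$.

When $y$ goes once around the origin, the identification with $\Sigma'$ changes by the deck transformation $h$ with $\gamma(h)=\pm1/A$. We fix the sign of $\Gamma\simeq F_n^{2g}$ so that $\gamma(h)=-1/A$. The $A$-th power of the determinant of $w$ on the quotient $(p,j)$ is $\prod_yy^{(\beta_y)_{pj}}$. So $\mcL_b$ is the exterior product of the Kummer sheaves with monodromy $\ee(b\cdot\beta_y/A)$ in $y$.

Let $\mcP=\bigoplus_\beta\mcP_\beta x^\beta$ be the graded variation on $\Gm$ with fiber $\colim_{I\neq\emptyset}(\mcV_I)_\xi$ and with monodromy $\ee(b\cdot\beta/A)\,h$ on $\mcP_\beta$. By \eqref{eq:logA}, we may replace the integrand at $\sum r_y[y]$ by the coefficient of $x^\alpha$ in
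\[\bigotimes_y(\Sym\mcP_y)_{\text{rank }r_y}\,\langle-\delta(\alpha)/2\rangle.\]
On each stratum of the space of divisors, this tensor product is $\bigoplus_j(\mathrm{add}_*\mcP^{\boxtimes j})^{S_j}$. Here $\mathrm{add}$ sends $(y_1,\dots,y_j)$ to $\sum r_i[y_i]$ on the summand of ranks $r_1,\dots,r_j$. By the K\"unneth formula,
\[\hat Z=\LL^{\delta(\alpha)/2}\Coeff_{x^\alpha}\Exp\int_{\Gm}\mcP.\]

The monodromy of $\mcP_\beta$ has finite order, so its integral is $q-1$ times the class of its invariants. The $A$-th power of the monodromy is $\ee(b\cdot\beta)$. So there are no invariants unless $b\cdot\beta\in\Z$. In that case the monodromy is the action of $h$ twisted by the character $\ee(-(b\cdot\beta)\gamma)$. By Proposition \ref{log}, $\int_{\Gm}\mcP$ is exactly the argument of $\Exp$ in \eqref{eq:main}.

It remains to compare $\hat Z$ with $Z_{\gamma,\kappa}$. They differ in three ways, none of which affects the Fermionic shift.

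First, $\hat X^{w,\gamma}=(X^{w,\gamma}\times\Gm^{2g})/\Gamma$, and $\mcL$ is the local system attached to this cover and to the Poincar\'e dual of $\kappa$. We fix the sign of the cup product so that $\mcL$ selects the $\kappa$-isotypic part. As $\Gamma$ acts trivially on $H_c^*(\Gm^{2g})$, this contributes a factor $(\LL-z)^{2g}$.

Second, the scalars in $Z_{\GL_n}(w)$ act trivially. By the Leray--Hirsch theorem for the determinant line bundle, they contribute $[H_c^*(B\Gm)]=(\LL-1)^{-1}$.

Third, let $\bar w\in\PGL_n$ be the image of $w$. Then $Z_{\GL_n}(w)/\Gm$ is the identity component of $Z(\bar w)$. The semisimple classes of $\GL_n$ over $[\bar w]$ form the torus $\Gm/\pi_0Z(\bar w)$, and the monodromy of the integrand along it is the action of $\pi_0Z(\bar w)$. Integrating over this torus takes invariants under that group and multiplies by $q-1$. Altogether,
\[\hat Z=\frac{(q-1)(\LL-z)^{2g}}{\LL-1}\,Z_{\gamma,\kappa},\]
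which proves \eqref{eq:main}.

\subsection{Counting twisted points}

We prove \eqref{eq:explicit}. We use the equivariant form of Katz's theorem, recalled in \cite[Section 2.3]{dAM}. Suppose that a finite group acts on a variety, and that for each element $h$ the number of fixed points of $h\circ\mathrm{Frob}_q$ is a polynomial in $q$. Then these polynomials are the traces on the $E$-polynomial. We apply this to the local systems framed along a fiber of $S\to\Sigma$, and to the connected group that changes the framings. Thus the trace of $h$ on $\UU_K|_{z=1}$ is given by counting the points of the $h$-twisted stacks, weighted by automorphisms. The counts below are rational functions of $q$. For the framed varieties they take integer values, so they are polynomials.

Let $h\in K$ have order $\ell$, and put $Q=q^\ell$ and $H=\GL_r(\F_Q)$. A twisted point of rank $r$ is a flagged $\F_Q$-local system on $S$ with a semilinear action of $h$. Equivalently, it is a flagged homomorphism from the fundamental group of the punctured surface $S/\langle h\rangle$ to $H\rtimes\mathrm{Gal}(\F_Q/\F_q)$ that lifts the given surjection onto the Galois group, up to conjugation by $H$.

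Frobenius' formula holds for such homomorphisms, with the sum restricted to the Galois-invariant irreducible characters $\theta$ of $H$. This is the cyclic case of \cite[Theorem 3.1]{dAM}. For a flag type with parabolic subgroup $MU\subset H$, the sum over all flags of the elements of their unipotent radicals acts on $\theta$ by the scalar $\frac{|H|}{\theta(1)}\frac{\dim\theta^U}{|M|}$. After normalizing by $q^{-\delta/2}$, the trace of $h$ is therefore
\[\sum_r\sum_\theta\Big(\frac{Q^{r^2/2}\theta(1)}{|H|}\Big)^{(2-2g-k)|K|/\ell}\ \prod_{p\in P}\Big(\sum_{r_1+r_2+\dots=r}\frac{\dim\theta^U}{|M|}\prod_jQ^{r_j^2/2}x_{pj}^{\ell r_j}\Big)^{|K|/\ell},\]
where $M=\prod_j\GL_{r_j}(\F_Q)$.

Under Harish-Chandra induction and restriction, the characters of all the groups $\GL_r(\F_Q)$ form a Hopf algebra. It is a tensor product of copies of the ring of symmetric functions, one for each cuspidal character $c$. The irreducible characters are the products $\theta=\prod_cs_{\lambda(c)}$ \cite{Zel}. Green's degree formula \cite[Chapter IV]{Mac} can be written as
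\[\frac{Q^{r^2/2}\theta(1)}{|H|}=\prod_c\psi_{\ell\deg c}\big(s_{\lambda(c)}(\mathbf q)\big).\]
The functor $\theta\mapsto\theta^U$ is the coproduct. So the inner sum at $p$ is $\prod_c\psi_{\ell\deg c}(s_{\lambda(c)}(\mathbf x_p\mathbf q))$, and $\theta$ contributes $\prod_c\psi_{\ell\deg c}(\Omega_{\lambda(c)})^{|K|/\ell}$.

The cuspidal characters correspond Galois-equivariantly to the closed points of $\Gm$ over $\F_Q$. So an invariant $\theta$ is given by a partition for each closed point of $\Gm$ over $\F_q$. Such a point of degree $j$ splits over $\F_Q$ into $\gcd(j,\ell)$ points of degree $j/\gcd(j,\ell)$. It contributes the factor
\[\sum_\lambda\psi_{\operatorname{lcm}(j,\ell)}(\Omega_\lambda)^{|K|\gcd(j,\ell)/\ell}=(\psi_j\Omega_K)(h),\]
because $h^j$ has order $\ell/\gcd(j,\ell)$. Let $N_j$ be the number of closed points of degree $j$. We obtain $\UU_K|_{z=1}=\prod_j(\psi_j\Omega_K)^{N_j}$. Since $\sum_{j\mid i}jN_j=q^i-1$, this product is $\Exp((q-1)\Log\Omega_K)$. The proof of Theorem \ref{main} is complete. \qed

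\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor:mirror}]
The groups $\mathsf C(\Lambda,\mcD)$ are exactly the subgroups of $\Gamma^2$ of order $|\Gamma|$ on which $\langle\kappa,\gamma\rangle=1$. Indeed, let $\Lambda$ be the first projection of such a subgroup. The kernel of this projection lies in $\Lambda^\perp$, and equals it by counting. So $\mcD(\gamma,\gamma')=\langle\kappa,\gamma'\rangle$ is well defined and alternating. This class of subgroups is stable under $\SL_2(\Z)$.

Apply the same matrix to $(\gamma,\kappa)$ and to $(a,b)$. This changes neither the cover $S$, nor the set of $\beta$ in \eqref{eq:main}, nor the determinant $(a\cdot\beta)\kappa-(b\cdot\beta)\gamma$. The second claim follows.

For $\SL_n/F_d$ without discrete torsion, $\mathsf C=F_d^{2g}\times F_{n/d}^{2g}$. The substitution $(\gamma,\kappa,a,b)\mapsto(-\kappa,-\gamma,b,a)$ also preserves \eqref{eq:main}, and it exchanges $d$ and $n/d$. This proves the first claim.
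\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
The trace of $h$ on $\UU_K$ involves only vectors $\beta$ divisible by the order of $h$. The same then holds for $\Log\UU_K=\sum_j\frac{\mu(j)}j\psi_j\log\UU_K$. If one flag is full, every $0<\beta\leq\alpha$ is indivisible. So each space of invariants in \eqref{eq:main} has class $\BB_{K,\beta}(1)/|K|$. This depends only on the genus of $S$ and on its number of punctures over each $p$, hence only on $|K|$.

Write $\mcD$ as the $r'$-th power of the cup product, with $\gcd(r',d)=r$. Let $C_0\subset(\Q/\Z)^2$ be generated by $(\frac1d,\frac{r'}n)$ and $(0,\frac dn)$. Then $\mathsf C(F_d^{2g},\mcD)=\Hom(\pi_1(\Sigma),C_0)$, and $K$ is the image of the homomorphism. So the sum of the $Z_{\gamma,\kappa}$ depends only on the isomorphism class of $C_0$. By elementary divisors, $C_0\simeq\Z/d_0\Z\times\Z/\frac n{d_0}\Z$, where $d_0=\gcd(d,\frac nd,r)$.
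\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mhs}]
Take $\gamma=0$, so that $\Sigma'=\Sigma$ and $K_0=K$. By genericity, $\xi$ lies on no $T_\mcJ$ with $\mcJ\neq\{I\}$. So $(\mcH^*\mcF_I)_\xi=(\mcV_I)_\xi$, and likewise on $S$. Theorem \ref{formula}(1) and \eqref{eq:colim} give an isomorphism of graded mixed Hodge structures
\[H_c^*(\fM^a_\alpha(\Sigma),\mcL)\simeq\Big(\bigoplus_{\tilde\beta\mapsto\alpha}H_c^*(\fM^a_{\tilde\beta}(S),\mcL)\Big)^K\langle-F\rangle.\]
By the description of the sectors in Section \ref{sec:contributions}, the quotient by $K$ of the stack on the right is a $\Gm$-gerbe over the $\kappa$-fixed locus of $\hat X/\PGL_n$. As in that section, the two sides are those of the corollary tensored with $H_c^*(\Gm^{2g}\times B\Gm)$. The top degree part of this factor is a Tate line. So the factor can be cancelled, by the Krull--Schmidt theorem and descending induction on the degree.
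\end{proof}

\begin{rmk}
Taking $a$ rational in Corollary \ref{cor:mirror} loses nothing. Formula \eqref{eq:main} depends on $a$ only through the set of $\beta\leq\alpha$ with $a\cdot\beta\in\Z$ and the values of $a\cdot\beta$ on it. A sufficiently general $\Q$-linear retraction $\C\to\Q$ preserves both.
\end{rmk}

\begin{rmk}
Corollary \ref{cor:mhs} is false without genericity if the fixed locus is read as the stack of direct images from $S$. This is why we use all semisimple automorphisms. Take $n=4$, $g\geq2$, trivial flags, $a=0$ and $\kappa$ of order two. By Proposition \ref{log}, the two sides are, up to the same factor, the coefficients of $x^4$ in $\Exp\big((\Log\UU_K)^K\big)$ and in $(\UU_K)^K$. They differ by the symmetric square of the anti-invariant part of the rank one term of $\UU_K$, which is not zero.
\end{rmk}

\end{document}
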